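# From Two Linear Virasoro Symmetries to the Drinfeld–Sokolov Hierarchies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the polynomial hierarchies with nondegenerate dispersion relation whose tau function admits the two linear Virasoro symmetries $V_0$ and $V_1$. They are exactly the Drinfeld–Sokolov hierarchies of types A, D and E. No Hamiltonian structure, Frobenius manifold or string symmetry is assumed, and the spectrum is not prescribed. In particular, the known characterization of the hierarchies of type D by the axioms of Dubrovin and Zhang holds with the bi-Hamiltonian axiom replaced by a condition on the linear terms, and with only two Virasoro operators.

**Key words:** Virasoro symmetry, tau function, dispersion relation, root system, Drinfeld–Sokolov hierarchy

## 1. Introduction

The linear action of Virasoro operators on a tau function is a main link between integrable hierarchies and intersection theory. Dubrovin and Zhang [DZ] built their classification program on it. They consider hierarchies with the following properties:

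- (A1) there is a bi-Hamiltonian structure whose leading term comes from a semisimple Frobenius manifold;
- (A2) there is a tau function;
- (A3) linear operators $V_j$, $j\ge-1$, determined by the spectrum of the Frobenius manifold, act on the tau function as symmetries.

Wu [W1] used the additional symmetries of the two-component BKP hierarchy to establish (A3) for the Drinfeld–Sokolov hierarchy [DS] of type $D_n$. He concluded that it is the hierarchy singled out by (A1)–(A3) for the Frobenius manifold of the Coxeter group $D_n$. This was extended to all simply-laced types in [W2, LRZ]; see also the earlier work [HMS]. Liu, Wang and Zhang [LWZ] then proved that a tau-symmetric bi-Hamiltonian deformation of a semisimple principal hierarchy has linearizable Virasoro symmetries precisely when its central invariants all equal $1/24$.

These characterizations start from a given Frobenius manifold and use its bi-Hamiltonian structure together with the whole family $V_j$. We show that all of this structure can be recovered from $V_0$ and $V_1$.

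Fix real numbers
$$0<\nu_1<\nu_2\le\dots\le\nu_n<1$$
and a nondegenerate symmetric matrix $(\eta^{\alpha\alpha'})$, with inverse $(\eta_{\alpha\alpha'})$, such that $\eta^{\alpha\alpha'}=0$ unless $\nu_\alpha+\nu_{\alpha'}=1$. Then $\nu_\alpha+\nu_{n+1-\alpha}=1$. The times $t_a$ are labelled by $a=(\alpha,p)$ with $1\le\alpha\le n$ and $p\ge0$. We write
$$|a|=\nu_\alpha+p,\qquad a+j=(\alpha,p+j),\qquad \partial_a=\partial/\partial t_a .$$
We abbreviate $(\alpha,0)$ to $\alpha$ and put $x=t_1$. For $j\ge-1$ the Virasoro operators are
$$
\begin{aligned}
V_j={}&\sum_a|a|\,t_a\partial_{a+j}+\frac12\sum_{p+q=j-1}\eta^{\alpha\alpha'}\partial_{\alpha,p}\partial_{\alpha',q}\\
&+\frac{\delta_{j,-1}}2\sum\eta_{\alpha\alpha'}\nu_\alpha\nu_{\alpha'}t_\alpha t_{\alpha'}+\frac{\delta_{j0}}4\sum\nu_\alpha(1-\nu_\alpha).
\end{aligned}\tag{1.1}
$$
Greek indices are summed, and terms with a negative second index are omitted. Up to a rescaling of the times, these are the operators of [DZ] for the spectrum $\mu_\alpha=\nu_\alpha-\frac12$.

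By a *hierarchy* we mean a compatible system
$$
\partial_a\partial_b\log\tau=\Omega_{ab}(u,u_x,u_{xx},\dots),\qquad u_\alpha=\partial_x\partial_\alpha\log\tau,\tag{1.2}
$$
with polynomial right-hand sides; see Section 2. Its linearization at $u=0$ has at most $n$ solutions $\exp(\sum k_at_a)$ with $k_1=1$. We call the hierarchy *nondegenerate* if there are exactly $n$. This condition involves only the linear terms of (1.2).

A linear change of the times is *admissible* if it mixes only times of equal weight $|a|$ and is the same for all $p$. It preserves the form of (1.1) and (1.2), replacing $\eta$ by a congruent matrix.

**Theorem 1.1.** *Let $n\ge2$, and suppose that $V_0$ and $V_1$ are symmetries of a nondegenerate hierarchy. Then $\nu_\alpha=m_\alpha/h$, where $m_\alpha$ and $h$ are the exponents and the Coxeter number of a simple Lie algebra $\mathfrak g$ of type $A_n$, $D_n$ or $E_n$. After an admissible change of the times, (1.2) is the Drinfeld–Sokolov hierarchy of $\mathfrak g$.*

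*Consequently the hierarchy is bi-Hamiltonian, admits every $V_j$ with $j\ge-1$ as a symmetry, and is the Dubrovin–Zhang hierarchy of the Frobenius manifold of the Weyl group of $\mathfrak g$.*

For $n\ge3$ and $h=2n-2$, the operators of [W1] have the form (1.1), with the $\nu_\alpha$ equal to $\frac1h,\frac3h,\dots,\frac{h-1}h$ and $\frac12$. So the hierarchy of type $D_n$ is, up to admissible changes, the only nondegenerate hierarchy with the symmetries $V_0,V_1$ of that paper.

That the simply-laced Drinfeld–Sokolov hierarchies satisfy the hypotheses follows from known results, quoted in Theorem 2.3. The new assertion is that no other hierarchy does. Nondegeneracy cannot be omitted, even if all the $V_j$ are symmetries (Remark 6.2).

The proof expands solutions in plane waves, as in Hirota's method [Hi]. The study of resonances of a dispersion law goes back to Zakharov and Schulman [ZS], and it also underlies the symbolic method in the classification of evolution equations [SW]. We find that $V_1$ determines the phase shift of two solitons, and that the poles of this phase shift force the plane waves to form a root system. The phase shift is the one familiar from twisted vertex operators [Le, KP, BK], and we use those operators in one step.

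Section 2 contains the definitions. Sections 3 and 4 treat plane waves and solitons. In Section 5 we obtain a root system with a Coxeter transformation. In Section 6 we show that these data determine the hierarchy and finish the proof. Some remarks are collected in Section 7.

## 2. Hierarchies with a tau function

Let $\mathcal A=\mathbb C[u_\alpha^{(s)}\mid 1\le\alpha\le n,\ s\ge0]$, with $\partial_xu_\alpha^{(s)}=u_\alpha^{(s+1)}$. Take elements $\Omega_{ab}=\Omega_{ba}\in\mathcal A$ without constant term such that $\Omega_{1\alpha}=u_\alpha$. Define derivations $D_a$, commuting with $\partial_x$, by $D_au_\alpha=\partial_x\Omega_{a\alpha}$. The family $\Omega$ is a *hierarchy* if
$$D_a\Omega_{bc}=D_b\Omega_{ac}\quad\text{for all }a,b,c.\tag{2.1}$$
The $D_a$ then commute, and $D_1=\partial_x$.

A *solution* over a commutative $\mathbb C$-algebra $B$ is a series $F=\log\tau\in B[[t]]$ satisfying (1.2).

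**Lemma 2.1.** *For arbitrary values in $B$ of $F$, $\partial_aF$ and $u_\alpha^{(s)}$ at $t=0$, there is exactly one solution.*

*Proof.* On a solution, $\partial_a$ acts on differential polynomials as $D_a$. Hence the derivatives of $F$ of order $r\ge2$ at $t=0$ must be the values of $D_{a_3}\cdots D_{a_r}\Omega_{a_1a_2}$. By (2.1) these are symmetric in all indices, so they define a series $F$. It is a solution, because $P\mapsto\exp(\sum t_aD_a)P$, followed by evaluation at the initial data, is an algebra homomorphism $\mathcal A\to B[[t]]$ taking $D_a$ to $\partial_a$. $\square$

An operator $V$ is a *symmetry* if, for every solution $F$ over $\mathbb C$, the series $G=V\tau/\tau$ satisfies the linearized equations
$$
\partial_a\partial_bG=\sum_{\alpha,s}\frac{\partial\Omega_{ab}}{\partial u_\alpha^{(s)}}\,\partial_x^{s+1}\partial_\alpha G.\tag{2.2}
$$
For $V=V_j$, each Taylor coefficient of (2.2) is a polynomial identity in finitely many of the data of Lemma 2.1. Therefore (2.2) then holds for solutions over any $B$.

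Give $u_\alpha^{(s)}$ the weight $\nu_\alpha+(s+1)\nu_1$.

**Lemma 2.2.** *If $V_0$ is a symmetry, then $\Omega_{ab}$ is homogeneous of weight $|a|+|b|$.*

*Proof.* Here $G=\sum|c|\,t_c\partial_cF+\mathrm{const}$. At $t=0$, equation (2.2) is Euler's identity for $\Omega_{ab}$. $\square$

A homogeneous power series in the $u_\alpha^{(s)}$ is a polynomial. So, in the presence of $V_0$, polynomiality amounts to regularity at $u=0$.

We need the following known facts. The Drinfeld–Sokolov hierarchy of $\mathfrak g$ always means the one for the untwisted affine algebra and the zeroth vertex.

**Theorem 2.3.** *Let $\mathfrak g$ be simple and simply laced.*

1. *([W2, BDY, DVY]) In the normal coordinates $u_\alpha$, the tau structure of the Drinfeld–Sokolov hierarchy is a hierarchy in the above sense, with $\nu_\alpha=m_\alpha/h$.*
2. *([W1], [W2, Theorem 1.1]) For a suitable $\eta$, all the operators (1.1) are symmetries of it.*
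3. *([W2]) Its tau functions are the solutions of the principal Kac–Wakimoto hierarchy [KW].*
4. *([DS, W1, LRZ]) It is bi-Hamiltonian and coincides with the Dubrovin–Zhang hierarchy for the Weyl group of $\mathfrak g$.*

In item 1, the Miura transformation to normal coordinates is homogeneous for positive weights, so its inverse is polynomial too.

By item 3, every root $\beta$ gives the one-soliton tau functions
$$1+c\exp\Big(\sum\beta_\alpha z^{m_\alpha+hp}t_{\alpha,p}\Big),$$
where $\beta_\alpha$ are the coordinates of $\beta$ in a suitable eigenbasis of a Coxeter transformation. One has $\beta_1\neq0$, and the roots form $n$ orbits under this transformation [Ko]. Taking $z=1/\beta_1$, different orbits give different exponentials. Thus the Drinfeld–Sokolov hierarchy is nondegenerate.

## 3. Plane waves

From now on $n\ge 2$, and $\Omega$ is a nondegenerate hierarchy with the symmetries $V_0$ and $V_1$.

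For a sequence $k=(k_a)$ put $\theta(k)=\sum k_at_a$. Let $\ell_{ab}(k)$ be the linear part of $\Omega_{ab}$ with $u_\alpha^{(s)}$ replaced by $k_1^{s+1}k_\alpha$, and set
$$f_{ab}(k)=k_ak_b-\ell_{ab}(k).$$
The linearization of (1.2) at $F=0$ reads $f_{ab}(\partial)G=0$. Let $\Sigma$ be the set of common zeros of the $f_{ab}$. We call its points *waves*, and a wave with $k_1=1$ *normalized*.

If a wave has $k_1=0$, then $f_{aa}(k)=k_a^2$, so $k=0$. By Lemma 2.2, $f_{ab}$ is homogeneous when $k_a$ has weight $|a|$. Hence $\Sigma$ is invariant under the scalings $k_a\mapsto e^{c|a|}k_a$, $c\in\mathbb C$.

**Lemma 3.1.**

1. *The vectors $(k_1,\dots,k_n)$ of the normalized waves form a basis of $\mathbb C^n$.*
2. *All $\nu_\alpha$ are rational.*
3. *As functions on $\Sigma$, the monomials $k_1^sk_\alpha$ with $s\ge1$ form a basis of the span of all monomials with at least two factors.*
4. *At a wave $k\ne0$, the common kernel of the differentials $df_{ab}$ is spanned by the vector $(|a|k_a)$.*

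*Proof.* Modulo the ideal generated by the $f_{ab}$, every monomial with at least two factors is a combination of the $k_1^sk_\alpha$ with $s\geq 1$. Hence the algebra
$$\mathcal B=\mathbb C[k]/(f_{ab},\,k_1-1)$$
is spanned by $k_1,\dots,k_n$. So there are at most $n$ normalized waves, and nondegeneracy means $\mathcal B\cong\mathbb C^n$. This gives item 1.

The scaling with $c=2\pi i/\nu_1$ permutes the normalized waves, and each $k_\alpha$ is nonzero on one of them. Thus $\nu_\alpha/\nu_1\in\mathbb Q$. Item 2 follows from $\nu_1+\nu_n=1$.

A linear relation on $\Sigma$ among the $k_1^sk_\alpha$ splits into homogeneous relations. Each of these has at most one term for each $\alpha$, so it is trivial by item 1. This proves item 3.

For item 4 we may assume $k_1=1$. The vector $(|a|k_a)$ lies in the kernel and has nonzero first component. A vector of the kernel with zero first component is a tangent vector to $\operatorname{Spec}\mathcal B$, and so it vanishes. $\square$

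Let $N$ be a common denominator of the $\nu_\alpha$, and write $(z\cdot k)_a=z^{N|a|}k_a$. We use the pairing
$$(k,k')=\sum\eta^{\alpha\alpha'}k_\alpha k'_{\alpha'}$$
both for sequences and for vectors of $\mathbb C^n$.

**Lemma 3.2.** *For every wave $k\neq0$ there is a number $\lambda(k)$ such that $k_{a+1}=\lambda(k)k_a$ for all $a$. It satisfies $\lambda(z\cdot k)=z^N\lambda(k)$.*

*Proof.* The series $F=\epsilon e^{\theta(k)}$ is a solution over $\mathbb C[\epsilon]/(\epsilon^2)$. For it,
$$V_1\tau/\tau=\epsilon\big(\theta(v)+\tfrac12(k,k)\big)e^{\theta(k)},\qquad v_a=|a|k_{a+1}.$$
Equation (2.2) says that $df_{ab}(v)=0$ at $k$. Now apply Lemma 3.1(4). $\square$

## 4. Solitons and their phase shifts

Take nonzero waves $k^1,\dots,k^r$ and let $B=\mathbb C[\epsilon_1,\dots,\epsilon_r]/(\epsilon_1^2,\dots,\epsilon_r^2)$. For $S\subset\{1,\dots,r\}$ put
$$k^S=\sum_{i\in S}k^i,\qquad \epsilon_S=\prod_{i\in S}\epsilon_i.$$
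The tuple of waves is *nonresonant* if $k^S\notin\Sigma$ whenever $|S|\ge2$.

**Lemma 4.1.** *For a nonresonant tuple there is a unique solution over $B$ of the form*
$$F=\sum_{S\ne\emptyset}C_S\,\epsilon_S\,e^{\theta(k^S)},\qquad C_{\{i\}}=1 .$$
*Its coefficients are determined by*
$$f_{ab}(k^S)\,C_S=Q_{ab,S},\qquad |S|\ge2,\tag{4.1}$$
*where $Q_{ab,S}$ is the coefficient of $\epsilon_Se^{\theta(k^S)}$ in the nonlinear part of $\Omega_{ab}$ evaluated on $F$.*

*Proof.* For such $F$, the system (1.2) is equivalent to (4.1). The number $Q_{ab,S}$ involves only the $C_T$ with $T\subsetneq S$, so uniqueness follows from nonresonance.

For existence we use induction on $r$. Let $S=\{1,\dots,r\}$, and let $F'$ be the sum over the proper subsets. It is a solution modulo $\epsilon_S$. By Lemma 2.1, the solution with the same initial data as $F'$ has the form $F'+\epsilon_SG$, and then
$$f_{ab}(\partial)G=Q_{ab,S}\,e^{\theta(k^S)}.$$
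The operators $f_{ab}(\partial)$ commute, whence $f_{cd}(k^S)Q_{ab,S}=f_{ab}(k^S)Q_{cd,S}$. Since some $f_{cd}(k^S)$ is nonzero, the equations (4.1) have a common solution $C_S$. $\square$

Write
$$\tau=e^F=\sum_SA_S\,\epsilon_S\,e^{\theta(k^S)}.$$
Then $A_S-C_S$ is a polynomial in the $C_T$ with $T\subsetneq S$. For two waves we write $A(k^1,k^2)=A_{\{1,2\}}=1+C_{\{1,2\}}$. This function is symmetric in $k^1,k^2$.

When $k^i$ is replaced by $z_i\cdot k^i$, the $A_S$ become rational functions of the $z_i$, regular at nonresonant tuples. Let $E_i=\frac1Nz_i\,\partial/\partial z_i$, and let $\lambda_i$ be the value of $\lambda$ on the $i$-th wave.

**Lemma 4.2.** *At nonresonant tuples,*
$$
\sum_{i\in S}E_iA_S=0,\qquad \sum_{i\in S}\lambda_iE_iA_S=\sum_{\substack{i,j\in S\\ i<j}}(k^i,k^j)\,A_S .\tag{4.2}
$$

*Proof.* The first equation follows from (4.1) and homogeneity. For the second, put
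$$\mathcal D=\sum_i\Big(\lambda_iE_i+\tfrac12(k^i,k^i)\,\epsilon_i\frac{\partial}{\partial\epsilon_i}\Big).$$
The series $\mathcal D\tau/\tau$ is a derivative of a family of solutions with respect to parameters, so it satisfies (2.2). Hence so does $G=(V_1-\mathcal D)\tau/\tau$.

By Lemma 3.2, $\lambda_iE_i\theta(k^i)=\sum_a|a|\,t_ak^i_{a+1}$. Therefore
$$(V_1-\mathcal D)\tau=\sum_SW_S\,\epsilon_S\,e^{\theta(k^S)},$$
where $W_S$ is the right side minus the left side of the second equation in (4.2). Clearly $W_S=0$ for $|S|\le1$.

Suppose $S$ is minimal with $W_S\ne0$, and set $\epsilon_i=0$ for $i\notin S$. Then $G=W_S\epsilon_Se^{\theta(k^S)}$, and (2.2) gives $f_{ab}(k^S)=0$ for all $a,b$. This contradicts nonresonance. $\square$

**Lemma 4.3.** *Every nonzero wave $k$ has $\lambda(k)\ne0$. For nonzero waves $k,k'$, the pair $k,\,y\cdot k'$ is nonresonant for generic $y$, and $A(k,y\cdot k')\to1$ as $y\to0$.*

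*Proof.* Call a nonzero wave *axial* if $k_1$ is its only nonzero component. Let $k$ be a nonzero wave that is not axial. By Lemma 3.1(4), $c=\partial f_{ab}/\partial k_1$ is nonzero at $k$ for some $a,b$. Since $\nu_1$ is strictly the smallest weight,
$$f_{ab}(k+y\cdot k')=c\,k_1'\,y^{N\nu_1}(1+O(y)).$$
The right side of (4.1) is a combination of products of $k_1^sk_\alpha$ and $(y\cdot k')_1^{s'}(y\cdot k')_{\alpha'}$ with $s,s'\ge1$. So it is $O(y^{2N\nu_1})$. Thus $A(y)=A(k,y\cdot k')$ is a well-defined rational function with $A(0)=1$. Equations (4.2) become
$$
\big(\lambda(k')y^N-\lambda(k)\big)\,\frac{y\,A'(y)}{A(y)}=N\,(k,y\cdot k').\tag{4.3}
$$

The right side of (4.3) is a combination of $y,\dots,y^{N-1}$, while $yA'/A$ is bounded at $0$ and at $\infty$. So if $\lambda(k)=0$ or $\lambda(k')=0$, the right side vanishes, and $(k,k')=0$.

If a non-axial wave had $\lambda=0$, it would therefore be orthogonal to all waves. This is impossible by Lemma 3.1(1), since its first component is nonzero.

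An axial wave has $\lambda=0$. If one existed, all non-axial waves would be orthogonal to it, that is, they would have $k_n=0$. Axial waves also have $k_n=0$, since $n\ge2$. This again contradicts Lemma 3.1(1). So there are no axial waves, and the lemma is proved. $\square$

For $\beta\in\mathbb C^n$ define $k(\beta,z)_{\alpha,p}=\beta_\alpha z^{N(\nu_\alpha+p)}$, and let
$$R=\{\beta\ne0\mid k(\beta,1)\in\Sigma\},\qquad \sigma=\operatorname{diag}(e^{2\pi i\nu_1},\dots,e^{2\pi i\nu_n}),\qquad\omega=e^{2\pi i/N}.$$
By Lemmas 3.2 and 4.3, the nonzero waves are exactly the $k(\beta,z)$ with $\beta\in R$ and $z\ne0$, and $\lambda=z^N$ on them. The set $R$ is finite, and $\beta_1\ne0$ for $\beta\in R$.

The map $\sigma$ is an isometry without nonzero fixed vectors. It preserves $R$, because $k(\sigma\beta,z)=k(\beta,\omega z)$. Its eigenspaces are the weight spaces of $\mathbb C^n$, so the span of $R$ is invariant under scalings. By Lemma 3.1(1), $R$ spans $\mathbb C^n$.

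Consider the polynomials
$$\varphi=k_{1,0}k_{1,2}-k_{1,1}^2,\qquad\psi_\alpha=k_{\alpha,1}k_{1,0}-k_{\alpha,0}k_{1,1}.$$
Each has the form $k_ak_b-k_ck_d$ and vanishes on $\Sigma$. So $\ell_{ab}=\ell_{cd}$ by Lemma 3.1(3), and the polynomial equals $f_{ab}-f_{cd}$. Lemma 3.2 gives
$$
\varphi(k^S)=\sum_{\substack{i,j\in S\\ i<j}}k_1^ik_1^j(\lambda_i-\lambda_j)^2,\qquad
\psi_\alpha(k^1+k^2)=(\lambda_1-\lambda_2)(k^1_\alpha k^2_1-k^2_\alpha k^1_1).\tag{4.4}
$$
The first formula shows that generic tuples of any length are nonresonant.

**Proposition 4.4.** *For $\beta,\gamma\in R$, the numbers $(\sigma^j\beta,\gamma)$ are integers, and*
$$
A_{\beta\gamma}(y):=A\big(k(\beta,1),k(\gamma,y)\big)=\prod_{j=0}^{N-1}(1-\omega^jy)^{(\sigma^j\beta,\gamma)} .\tag{4.5}
$$
*Moreover:*

1. *$(\beta,\beta)$ is even, and $\prod_{j}(-\omega^j)^{(\sigma^j\beta,\gamma)}=1$;*
2. *$(\beta,\gamma)\ge-2$, and $(\beta,\gamma)\ge-1$ if $\beta$ and $\gamma$ are not proportional;*
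3. *if $(\beta,\gamma)<0$, then $\beta+\gamma\in R\cup\{0\}$.*

*Proof.* By (4.3),
$$\frac{A_{\beta\gamma}'}{A_{\beta\gamma}}=\frac{N\,(\beta,y\cdot\gamma)}{y\,(y^N-1)}.$$
This function is regular at $0$ and is $O(y^{-2})$ at infinity. Its residue at $y=\omega^{-j}$ is $(\beta,\sigma^{-j}\gamma)=(\sigma^j\beta,\gamma)$. Since $A_{\beta\gamma}$ is rational with $A_{\beta\gamma}(0)=1$, the residues are integers and (4.5) holds. The exponents in (4.5) add up to zero.

Symmetry and homogeneity give $A_{\beta\gamma}(y)=A_{\gamma\beta}(1/y)$. So the order of $A_{\beta\beta}$ at $y=1$ is even, and $A_{\beta\gamma}(\infty)=1$. This is item 1.

The order of $A_{\beta\gamma}$ at $y=1$ is $(\beta,\gamma)$. By (4.1), for every linear combination $f$ of the $f_{ab}$, the product
$$f\big(k(\beta,1)+k(\gamma,y)\big)\,\big(A_{\beta\gamma}(y)-1\big)$$
is a polynomial in $y$. For $f=\varphi$ the first factor has a double zero at $y=1$. If $\beta,\gamma$ are not proportional, it has a simple zero for some $f=\psi_\alpha$. This proves item 2.

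If $\beta+\gamma\notin R\cup\{0\}$, then $k(\beta+\gamma,1)\notin\Sigma$. For some $f$ the first factor is then nonzero at $y=1$, which proves item 3. $\square$

## 5. The root system and the Coxeter transformation

**Proposition 5.1.** *The set $R$ is a simply-laced root system of rank $n$, with $(\beta,\beta)=2$ for all $\beta\in R$.*

*Proof.* We use Proposition 4.4 and the identity
$$\sum_{j=0}^{N-1}\sigma^j\gamma=0.\tag{5.1}$$
Call $(\beta,\beta)$ the norm of $\beta$. If $\beta\in R$ had negative norm, then $2\beta\in R$ would have norm less than $-2$, which is excluded. So all norms are even and nonnegative.

Let $\beta\in R$ have the largest norm $m$, and suppose $m>2$. By (5.1), $(\beta,\gamma)<0$ for some $\gamma=\sigma^j\beta$. If $\gamma$ is proportional to $\beta$, then $\gamma=-\beta$ and $(\beta,\gamma)=-m<-2$. Otherwise $\beta+\gamma\in R$ has norm $2m-2>m$. Both cases are impossible. So all norms are $0$ or $2$, and $(\beta,\gamma)=-2$ only when $\gamma=-\beta$.

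Suppose $\beta\in R$ has norm $0$. If $(\beta,\gamma)<0$ for some $\gamma\in R$, then $(\beta,\gamma)=(\beta,\beta+\gamma)=-1$. So $\beta+\gamma$ and $2\beta+\gamma$ lie in $R$, and the latter has norm $(\gamma,\gamma)-4<0$, which is impossible. Hence $(\beta,\gamma)\ge0$ for all $\gamma\in R$. By (5.1), $\beta$ is then orthogonal to $R$, so $\beta=0$, a contradiction. Thus all norms equal $2$.

By (5.1), $-\beta$ is a sum of elements of $R$. Take a shortest such sum. Its norm is $2$, so if it had at least two terms, two of them would have a negative product. These could be merged or cancelled. Hence $-\beta\in R$.

It follows that $|(\beta,\gamma)|\le1$ for $\gamma\ne\pm\beta$, and that $\gamma-(\beta,\gamma)\beta\in R$ for all $\beta,\gamma\in R$. Since $R$ is finite and spans $\mathbb C^n$, the proposition is proved. $\square$

Let $\mathfrak g$ be the semisimple Lie algebra with Cartan subalgebra $\mathfrak h=\mathbb C^n$ and root system $R$. Extend $(\,,\,)$ to an invariant form on $\mathfrak g$.

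We recall the twisted vertex operator construction [Le, KP], in the form of [BK, Section 4]. The isometry $\sigma$ lifts to an automorphism $\hat\sigma$ of finite order of the vertex algebra of the root lattice, and hence of $\mathfrak g$. For $d\in\mathbb Q$ put
$$\mathfrak g_d=\{X\in\mathfrak g\mid\hat\sigma X=e^{-2\pi id}X\}.$$
As $\sigma$ has no fixed vectors, twisted modules are obtained by tensoring the Fock space $\mathbb C[t]$ with representations of a group $G_\sigma$. This group is a central extension of a finite abelian group by $\mathbb C^\times$, and its commutator is $\prod_j(-\omega^j)^{-(\sigma^j\beta,\gamma)}$.

By Proposition 4.4(1), $G_\sigma$ is abelian, so we may take a one-dimensional representation. We obtain operators $X_{(d)}$ on $\mathbb C[t]$, for $X\in\mathfrak g_d$, with the following properties. Here $t_a$ has weight $|a|$.

- The operator $X_{(d)}$ lowers the weight by $d$, and
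$$[X_{(d)},Y_{(d')}]=[X,Y]_{(d+d')}+d\,(X,Y)\,\delta_{d+d',0}.\tag{5.2}$$
- The negative modes of the standard basis of $\mathfrak h$ are the multiplications by $|a|t_a$.
- The modes of a root vector $e_\beta$, applied to $1$, give the homogeneous components of $e^{\theta(k(\beta,1))}$ up to a nonzero factor.

**Proposition 5.2.** *The algebra $\mathfrak g$ is simple, $\sigma$ is a Coxeter transformation, and $\nu_\alpha=m_\alpha/h$.*

*Proof.* For $d>0$ let
$$K_d=\{X\in\mathfrak g_{-d}\mid X_{(-d)}1=0\}.$$
We first bound these spaces and then compute their dimensions.

For $Z\in\mathfrak g_0$ the polynomial $Z_{(0)}1$ is a constant. Write it as $(H,Z)$ with $H\in\mathfrak g_0$. For $X\in K_d$ and $Y\in\mathfrak g_d$, formula (5.2) gives
$$0=Y_{(d)}X_{(-d)}1=(H,[Y,X])+d\,(Y,X)=(Y,\,dX-[H,X]).$$
So $[H,X]=dX$. The nonzero eigenvalues of $\operatorname{ad}H$ come in opposite pairs, and there are at most $|R|$ of them, counted with multiplicity. Therefore
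$$\sum_{d>0}\dim K_d\le|R|/2.\tag{5.3}$$

The image of the map $X\mapsto X_{(-d)}1$ is spanned by the $t_a$ with $|a|=d$ and by the components of weight $d$ of the series $e^{\theta(k(\beta,1))}$. The number of these $t_a$ is $\dim(\mathfrak g_{-d}\cap\mathfrak h)$. Modulo them, the dimension of the image is the rank of the matrix of values, at the waves $k(\beta,1)$, of the monomials of weight $d$ with at least two factors. Lemma 3.1(3) computes this rank. With $\kappa(d)=\dim\mathfrak g_{-d}-\dim(\mathfrak g_{-d}\cap\mathfrak h)$, we get
$$\dim K_d=\kappa(d)-\#\{\alpha\mid d-\nu_\alpha\in\nu_1\mathbb Z_{>0}\}.\tag{5.4}$$

For large $d$ we have $K_d=0$, so
$$\kappa(d)=\#\{\alpha\mid d-\nu_\alpha\in\nu_1\mathbb Z\}.\tag{5.5}$$
Both sides of (5.5) have the integer period $N\nu_1$, so (5.5) holds for all $d$. Also $\sum_{0<d\le1}\kappa(d)=|R|$. Summing (5.5) over a period therefore gives $|R|=n/\nu_1$. Substituting (5.5) in (5.4), we find
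$$\dim K_d=\#\{\alpha\mid\nu_\alpha-d\in\nu_1\mathbb Z_{\ge0}\}.\tag{5.6}$$
Since $\sum\nu_\alpha=n/2$,
$$\sum_{d>0}\dim K_d=\sum_\alpha\Big\lceil\frac{\nu_\alpha}{\nu_1}\Big\rceil\ge\frac n{2\nu_1}=\frac{|R|}2 .$$

By (5.3) this is an equality. So the numbers $m_\alpha=\nu_\alpha/\nu_1$ are integers, and so is $h=1/\nu_1=m_1+m_n$. Equality in (5.3) also shows that $H$ is regular semisimple. Moreover, for the Cartan subalgebra centralizing $H$, the space $K_d$ is the sum of the root spaces whose roots take the value $d$ on $H$, and these roots, for all $d>0$, form a positive system.

By (5.6), the positive roots take values in $\frac1h\mathbb Z_{>0}$ on $H$, and exactly $n$ of them take the value $1/h$. These must be the simple roots. Hence the number of roots of height $j$ is $\#\{\alpha\mid m_\alpha\ge j\}$. By [Ko], the $m_\alpha$ are the exponents of $\mathfrak g$. The exponent $1$ occurs once, so $\mathfrak g$ is simple. Its Coxeter number is $|R|/n=h$.

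The automorphisms $\hat\sigma$ and $\exp(2\pi i\operatorname{ad}H)$ both fix $H$, and they agree on $K_{1/h}$, which is spanned by the simple root vectors. So they are equal. Thus $\hat\sigma$ is inner, and $\sigma$ lies in the Weyl group.

Finally, the functional $\beta\mapsto\beta_1$ is an eigenvector for $\sigma$ with eigenvalue $e^{2\pi i/h}$, and it vanishes on no root. The elements of the Weyl group having a regular eigenvector with a given eigenvalue form one conjugacy class [Sp, Theorem 4.2]. For the eigenvalue $e^{2\pi i/h}$ this is the Coxeter class. $\square$

## 6. The hierarchy associated to a root system

It remains to recover the nonlinear terms from $R$.

**Proposition 6.1.** *Let $\Omega$ and $\Omega'$ be nondegenerate hierarchies with the same symmetries $V_0,V_1$ and the same set $R$. Then $\Omega=\Omega'$.*

*Proof.* The two hierarchies have the same waves. By Lemma 3.1(3) they have the same linear parts. Suppose they differ. Let $r\ge2$ be the lowest polynomial degree occurring in the differences $\Omega_{ab}-\Omega'_{ab}$, and let $P_{ab}$ be the parts of degree $r$.

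Fix $\beta^1,\dots,\beta^r\in R$, and put $k^i=k(\beta^i,z_i)$ and $S=\{1,\dots,r\}$. By (4.1), $C_T=C'_T$ for every proper subset $T$ of $S$. The difference $\Delta=A_S-A'_S=C_S-C'_S$ satisfies
$$f_{ab}(k^S)\,\Delta=\hat P_{ab}(k^1,\dots,k^r).\tag{6.1}$$
Here $\hat P_{ab}$ is the coefficient of $\epsilon_S$ in $P_{ab}$ evaluated at $u_\alpha^{(s)}=\sum_i\epsilon_i(k_1^i)^{s+1}k^i_\alpha$.

Both $\Delta$ and $\prod_{i<j}A(k^i,k^j)$ satisfy (4.2). So their quotient $\Phi$, a rational function of the $z_i$, is annihilated by $\sum\lambda_i\partial/\partial\lambda_i$ and $\sum\lambda_i^2\partial/\partial\lambda_i$. In the coordinates $w_i=1/\lambda_i$, these vector fields generate dilations and translations.

Take generic positive $z_i$ with $w_1<\dots<w_r$. Along the curve
$$w_i(\rho)=w_1+\rho\,(w_i-w_1),\qquad\rho\ge1,$$
the function $\Phi$ is meromorphic in $\rho$ with zero derivative, so it is constant. We compute its limit as $\rho\to\infty$.

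The wave $k^1$ stays fixed, while $k^j_a=O(\rho^{-|a|})$ for $j\ge2$. Hence
$$\hat P_{ab}=O(\rho^{-2(r-1)\nu_1}).$$
On the other hand, (4.4) gives
$$\varphi(k^S)=\rho^{-\nu_1}\Big(k_1^1\lambda_1^2\sum_{j\ge2}\beta_1^j\,(w_j-w_1)^{-\nu_1}+o(1)\Big),$$
and the leading coefficient is nonzero for generic $w_i$. Since $\varphi$ is a combination of the $f_{ab}$, equation (6.1) shows that $\Delta\to0$.

By (4.5), $A(k^1,k^j)\to1$. For $2\le i<j$, the ratio $z_j/z_i$ tends to a number in $(0,1)$, so $A(k^i,k^j)$ has a finite nonzero limit. Therefore $\Phi=0$ on the curve. The starting points are Zariski dense, so $\Delta=0$ identically.

Now (6.1) shows that $\hat P_{ab}$ vanishes on $\Sigma^r$. The functions $k_1^{s+1}k_\alpha$ are linearly independent on $\Sigma$, so their $r$-fold tensor products are linearly independent on $\Sigma^r$. Hence the polarization of $P_{ab}$ vanishes, and $P_{ab}=0$ for all $a,b$. This contradicts the choice of $r$. $\square$

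*Proof of Theorem 1.1.* Propositions 5.1 and 5.2 give a simple simply-laced algebra $\mathfrak g$ with $\nu_\alpha=m_\alpha/h$. Let $\Omega'$ be its Drinfeld–Sokolov hierarchy, with matrix $\eta'$. By Theorem 2.3 and the discussion after it, $\Omega'$ satisfies our hypotheses.

Apply the same two propositions to $\Omega'$. Its set $R'$ is a simply-laced root system with exponents $m_\alpha$, so it has the same type as $R$. The diagonal matrix $\sigma$ is a Coxeter transformation of both. Since Coxeter transformations are conjugate, there is an isometry
$$g:(\mathbb C^n,\eta)\to(\mathbb C^n,\eta'),\qquad gR=R',\qquad g\sigma=\sigma g.$$
It preserves the weight spaces, so the substitution $t_{\alpha,p}=\sum_{\alpha'}g_{\alpha'\alpha}t'_{\alpha',p}$ is admissible. This substitution multiplies $x$ by a constant and changes the $u_\alpha$ linearly. It turns $\Omega$ into a nondegenerate hierarchy with the same operators $V_0,V_1$ as $\Omega'$ and with the set $R'$.

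By Proposition 6.1, that hierarchy is $\Omega'$. The last assertion of the theorem follows from items 2 and 4 of Theorem 2.3. $\square$

**Remark 6.2.** Nondegeneracy is necessary. Take the hierarchy of type $A_2$, with times $t_m$ for $3\nmid m$, and let $e(m)$ be the integer nearest to $m/3$. The rescaling $t_m\mapsto c^{e(m)}t_m$ multiplies each $V_j$ by a power of $c$. It replaces $\Omega_{lm}(u_1,u_2)$ by
$$c^{e(l)+e(m)}\,\Omega_{lm}(u_1,u_2/c).$$
A monomial of $\Omega_{lm}$ of degree $r$ in $u_2$ and its derivatives has
$$3r\le l+m\le3\big(e(l)+e(m)\big)+2.$$
So the rescaled hierarchy is polynomial in $c$. Its value at $c=0$ is again a hierarchy with all the symmetries $V_j$, $j\ge-1$. It has $\Omega_{22}=0$, so $k_2=0$ on every wave, and there is at most one normalized wave. It is therefore degenerate, and no admissible change turns it into a Drinfeld–Sokolov hierarchy.

## 7. Concluding remarks

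For nondegenerate polynomial hierarchies, axiom (A1) and the rest of axiom (A3) follow from the existence of a tau function with the symmetries $V_0$ and $V_1$. Even the spectrum is forced. In particular, no such hierarchy has the spectrum of a Coxeter group that is not simply laced.

The assumption $n\ge2$ was used only to obtain $\lambda\ne0$ in Lemma 4.3. For $n=1$ the same proof characterizes the KdV hierarchy, provided that $k_{1,1}\ne0$ on the normalized wave.

Our argument needs regularity at $u=0$ and $0<\nu_\alpha<1$. It therefore does not cover Frobenius manifolds with non-polynomial potentials, to which [DZ, LWZ] do apply. We also leave open the classification of degenerate hierarchies such as the one in Remark 6.2.
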